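# Almost Tight Bicriteria Approximations for Capacitated Survivable Network Design

Claude

*Autonomous unpublished manuscript*

## Abstract

An instance of the capacitated survivable network design problem (Cap-SNDP) is an undirected graph with $m$ edges, each with a cost and a capacity, together with vertex pairs that have flow requirements. The task is to buy a cheapest edge-set in which each pair can send its required flow. The problem is label-cover hard even for one pair. We ask what can be achieved when the requirements may be slightly relaxed.

We give a randomized polynomial-time algorithm that respects all capacities and delivers a $(1-\varepsilon)$ fraction of every requirement. For polynomially bounded requirements, its cost is within a factor $\varepsilon^{-2}\,2^{O(\sqrt{\log m\log\log m})}$ of the optimum. To our knowledge, no subpolynomial ratio was known for arbitrary capacities, even for one pair and a polylogarithmic loss in the requirement.

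The ratio is optimal up to a $\log\log m$ factor in the exponent. Under the randomized Exponential Time Hypothesis, a factor $2^{\Omega(\sqrt{\log m/\log\log m})}$ in the cost is unavoidable, even if the requirement may be missed by the same factor. Both results also hold for flexible connectivity between specified pairs.

## 1 Introduction

When all edges have the same capacity, survivable network design has a 2-approximation algorithm [Jai01]. With unequal capacities, good ratios are known for global connectivity. For example, Bansal, Cheriyan, Khanna and Simmons [BCKS25] obtain ratio $O(\log k)$ for Cap-$k$-ECSS, where every cut must have capacity $k$. They also obtain ratio 7 for its special case $(1,q)$-Flexible Graph Connectivity, or $(1,q)$-FGC.

The general problem, Cap-SNDP, has requirements between specified pairs, and it behaves very differently. Already for one pair, the knapsack-cover LP that underlies the global results has integrality ratio $\Omega(n)$ on $n$-vertex graphs [CCKK15], and the problem is label-cover hard [CKLN13].

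This hardness concerns solutions that meet the requirement exactly. A designer may well accept 99% of it. We show that such slack lowers the approximability threshold to $2^{(\log m)^{1/2\pm o(1)}}$, and that far more slack does not lower it further.

### 1.1 Related Work

Goemans et al. [GGP+94] gave an $O(\min\{m,r_{\max}\})$-approximation for Cap-SNDP, where $r_{\max}$ is the largest requirement. Carr et al. [CFLP00] introduced the knapsack-cover inequalities and obtained a ratio governed by the largest bond of the graph. Chakrabarty et al. [CCKK15] gave logarithmic ratios for global connectivity, and for the variant in which any number of copies of an edge may be bought.

Hajiaghayi et al. [HKKN11] showed that the single-pair problem contains Group Steiner Tree. They gave a polylogarithmic ratio when the costly edges of the solution must form a connected backbone. The single-pair problem is hard to approximate within $2^{\log^{1-\delta}n}$, unless NP has quasi-polynomial algorithms, both in directed graphs [EKS05, CCKK15] and in undirected graphs [CKLN13].

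The closest bicriteria results concern a related model in which all pairs send flow concurrently. There, polylogarithmic cost with polylogarithmic capacity violation is achievable if the capacities are *uniform* [AAZ10, AIK+14, KNPS14]. The two models coincide for one pair, so our lower bound rules out such a guarantee for general capacities.

Flexible connectivity was introduced in [AHM22]. For its spanning versions see [BCKS25, IV25]. For specified pairs, the ratios of [AHMS22, CJ23] grow polynomially with the number of failures.

### 1.2 Capacitated Network Design and the Cap-SNDP problem

The input is an undirected multigraph $G=(V,E)$ with $m$ edges and no isolated vertices, costs $c\in\mathbb Q_{\ge0}^E$, capacities $u\in\mathbb Z_{\ge1}^E$, and pairs $(s_i,t_i)$ with positive integer requirements $r_i$. For $F\subseteq E$, let $\lambda_F(s,t)$ be the maximum $s$–$t$ flow value in $(V,F)$. The set $F$ is feasible if $\lambda_F(s_i,t_i)\ge r_i$ for all $i$. We assume that $E$ is feasible, and write $\mathrm{opt}$ for the least cost of a feasible set.

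An *$(\alpha,\beta)$-approximation* returns $F$ with $c(F)\le\alpha\cdot\mathrm{opt}$ and $\lambda_F(s_i,t_i)\ge r_i/\beta$ for all $i$. Equivalently, it meets the requirements in full while exceeding capacities by a factor $\beta$.

Let $\tau$ be the number of distinct values of $\lceil\log r_i\rceil$. All logarithms are to base 2. Thus $\tau=1$ for a single pair or for equal requirements, and always $\tau=O(\log(2r_{\max}))$.

### 1.3 Flexible Connectivity between Specified Pairs

Here each edge is *safe* or *unsafe*. Pair $i$ must stay connected after any $r_i-1$ unsafe edges fail, where $r_i\le m+1$. This is Cap-SNDP with capacity 1 on unsafe edges and capacity $r_{\max}$ on safe edges. Taking all pairs, with $r_i=q+1$, gives $(1,q)$-FGC.

### 1.4 Our results

Our main result is the following algorithm.

**Theorem 1.** *There is a randomized algorithm that, given a Cap-SNDP instance and $\varepsilon\in(0,1)$, runs in expected polynomial time and returns $F$ with $\lambda_F(s_i,t_i)\ge(1-\varepsilon)r_i$ for all $i$ and*
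$$c(F)\le \tau\,\varepsilon^{-2}\,2^{O(\sqrt{\log m\log\log m})}\cdot\mathrm{opt}.$$

The factor $\tau$ is absorbed whenever $\log r_{\max}\le2^{\sqrt{\log m}}$. By [CKLN13], this ratio cannot be achieved without some slack in the requirements. Our second result shows that the exponent is nearly the right one.

**Theorem 2.** *Consider Cap-SNDP with one pair of requirement $r$, and all capacities in $\{1,r\}$.*

1. *For all constants $\alpha,\beta\ge1$, finding an $(\alpha,\beta)$-approximation is NP-hard.*
2. *For fixed $\delta>0$, there is no randomized polynomial-time $(\alpha,\alpha)$-approximation with $\alpha=2^{\log^{1/2-\delta}m}$, unless NP has randomized quasi-polynomial algorithms.*
3. *For some constant $c_0>0$, there is none with $\alpha=2^{c_0\sqrt{\log m/\log\log m}}$, unless 3SAT on $N$ variables can be solved in randomized time $2^{o(N)}$.*

Through the equivalence in Section 1.3, both theorems apply to flexible connectivity.

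**Corollary 3.** *In expected polynomial time, at cost $\varepsilon^{-2}2^{O(\sqrt{\log m\log\log m})}\,\mathrm{opt}$, one can keep each pair $i$ connected under every failure of fewer than $(1-\varepsilon)r_i$ unsafe edges. The lower bounds of Theorem 2 hold for this problem with one pair.*

We leave open the $\log\log m$ gap in the exponent, and whether $\tau$ can be removed for exponentially spread requirements.

### 1.5 Organization of the Paper

Section 2 states the known tools and outlines the algorithm. Section 3 proves the main structural result, which is independent of network design. Section 4 proves Theorem 1, and Section 5 proves Theorem 2.

## 2 Preliminaries: Techniques, Tools, and Overview of the Algorithm

### 2.1 Flows and networks

A *network* $\Gamma=(U,A,u,\ell)$ is an undirected multigraph with positive rational capacities $u$ and lengths $\ell$. Fix an orientation of each edge. A *flow* is any vector $z\in\mathbb R^A$. We write $\partial z$ for its vector of net outflows, $|z|$ for its vector of absolute values, and $\ell(z)=\sum_e\ell_e|z_e|$. Inequalities between vectors are coordinatewise. A *circulation* is a flow with $\partial z=0$.

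For probability distributions $\mu,\mu'$ on $U$, a *$\mu$–$\mu'$ flow* has $\partial z=\mu-\mu'$. We identify a vertex $v$ with the distribution $\chi_v$ concentrated on it. Cancelling cycles makes a flow acyclic without increasing $|z|$. An acyclic flow from $s$ to $t$ is a nonnegative combination of simple paths that follow its direction.

Let $y\ge0$ be a vector of capacities.

- A vector $d\in\mathbb R^U$ is *routable in $y$* if $d=\partial z$ for some $z$ with $|z|\le y$.
- Vertices $v,v'$ are *$q$-connected in $y$* if $q(\chi_v-\chi_{v'})$ is routable in $y$. This relation is transitive, by the max-flow min-cut theorem.
- A weighted graph $\omega$ *embeds in $y$* if there are $v$–$v'$ flows $g_{vv'}$ with $\sum\omega_{vv'}|g_{vv'}|\le y$.

### 2.2 Known tools

Below, $n\geq 2$ is the number of vertices. We apply Propositions 5 and 7 separately to each component of a graph.

**Proposition 4** (sparse covers [AP90]). *Given a graph with edge lengths, one can find in polynomial time a family $\mathcal K$ of vertex sets with the following properties. Every ball of radius 2 is contained in some member. Each $K\in\mathcal K$ lies within distance $O(\log n)$ of a centre $c_K$. Each vertex lies in $O(\log n)$ members.*

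**Proposition 5** (Räcke [Räc02]). *For a connected graph with capacities $y$, there are a capacitated tree $\mathcal T$, whose leaves are the vertices of the graph, and $v$–$v'$ flows $g_{vv'}$ for all pairs, such that:*

1. *every vector routable in $y$ is routable in $\mathcal T$;*
2. *every weighted graph $\omega$ on the leaves that embeds in $\mathcal T$ satisfies $\sum\omega_{vv'}|g_{vv'}|\le O(\log^3n)\,y$.*

**Proposition 6** (flow sparsifiers [LM10]). *For a graph with capacities $y$ and a vertex set $K$, there is a weighted graph $\omega$ on $K$ that embeds in $O(\log(2|K|))\,y$, such that every vector supported on $K$ and routable in $y$ is routable in $\omega$.*

**Proposition 7** (tree routings [Räc08]). *For a connected graph with capacities $y$, one can compute in polynomial time a distribution $(\lambda_T)$ over polynomially many linear maps $R_T$ from vectors of sum zero to flows. Each $R_T(\chi_v-\chi_{v'})$ is the flow of a $v$–$v'$ walk of polynomial length, and*
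$$\sum_T\lambda_T\sum_{e=vv'}y_e\,|R_T(\chi_v-\chi_{v'})|\le O(\log n)\,y.$$

We use two further standard facts. First, a Steiner forest of cost at most twice the value of the cut LP can be found in polynomial time [GW95].

Second, suppose that all entries of $\partial z$ are multiples of $q$. Then we can sample in polynomial time a flow $\tilde z$ with $\partial\tilde z=\partial z$ and $\mathbb E\tilde z=z$, in which each $z_e$ is rounded up or down to a multiple of $q$. This is done by random pushes around cycles of unrounded edges. Rounding never reverses a sign, so $\mathbb E|\tilde z|=|z|$.

### 2.3 Overview of the Algorithm

If every capacity is at least $q$, a flow can be rounded to multiples of $q$ at little loss. An edge $e$ that carries a nonzero multiple of $q$ can then pay its cost at the linear rate $c_e/q$. The difficulty is that large edges may be fed by small ones.

As in [BCKS25], we work with geometric capacity scales. We use only $D\approx\sqrt{\log m/\log\log m}$ scales $q_0<q_1<\cdots$, of ratio $b$. Going up one scale, we replace the current network by *virtual edges* of capacity at least $q_{j+1}$, each standing for a spread-out flow. This step loses polylogarithmic factors in cost and congestion. The total loss is $b\cdot(\log m)^{O(D)}$.

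The step is modelled on length-constrained expander hierarchies and flow shortcuts [HRG22, HHL+24, HLSW25]. Those constructions produce paths with few edges. We need paths all of whose edges have large capacity, and we give a direct construction.

This alone would violate capacities by the same large factor. To reduce the violation, we observe that rerouting a flow changes it by a circulation. Our LP has one circulation per scale and pair, and it imposes the true capacities on their *signed* sum. We round the LP without bias and average many independent roundings. The excess congestion then cancels.

## 3 Bundling Small Edges into Large Ones

For an integer $L\ge2$, call a network *$L$-bounded* if
$$|U|+|A|\le2^L,\qquad u(A)\le2^L\min_eu_e,\qquad \max_e\ell_e\le2^{L^2}\min_e\ell_e.$$
In this section, $\Gamma=(U,A,u,\ell)$ is $L$-bounded. All computations take time $2^{O(L)}$ times a polynomial in the input length.

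**Theorem 8** (bundling). *There is $\Lambda=L^{O(1)}$, $\Lambda\ge2$, for which the following holds. Given $\Gamma$ and $q>0$, we can compute a network $\Gamma'=(U',A',u',\ell')$ with $U'\supseteq U$, distributions $\mu_v$ on $U$ for $v\in U'$, with $\mu_v=\chi_v$ for $v\in U$, and a $\mu_v$–$\mu_{v'}$ flow $\varphi_a$ in $\Gamma$ for each edge $a=vv'\in A'$, such that:*

- **(B1)** *Each $u'_a$ is a positive multiple of $q$, $\ell(\varphi_a)\le\ell'_a$, and $\sum_au'_a|\varphi_a|\le\Lambda u$.*
- **(B2)** *For every $0\le y\le u$ there is $0\le y'\le u'$ with $\ell'(y')\le\Lambda\,\ell(y)$ and the following property. If $d$ is routable in $y$, and its support is pairwise $q$-connected in $y$, then $d$ is routable in $y'$.*
- **(B3)** *$|U'|+|A'|\le\Lambda(|U|+|A|)$, $u'(A')\le\Lambda u(A)$, and $\min\ell\le\ell'_a\le\Lambda2^L\max\ell$.*

Note that $\Gamma'$ does not depend on $y$, and that one vector $y'$ serves all $d$.

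### 3.1 Mixing within clusters

The first lemma puts prices on the edges so that nearby vertices can send their weight to a common distribution. Its distance-decaying demands are a variant of the exponential demands of [HRG22]. The price update follows [GK07].

**Lemma 9.** *Let $h>0$, let $0<W\le2u(A)$, and let $w\ge0$ be vertex weights with $w(U)\le W$. We can compute prices $x>0$ with $\sum_eu_ex_e\le W/4$, a family $\mathcal K$ of vertex sets, distributions $\mu_K$ for $K\in\mathcal K$, and $v$–$\mu_K$ flows $\psi_{v,K}$ for $v\in K$, such that:*

- **(M1)** *Each vertex lies in $O(L)$ sets. For each $v$, some set $K(v)$ contains all vertices within distance 2 of $v$ under the edge lengths $\ell/h+x$.*
- **(M2)** *$\ell(\psi_{v,K})=O(L^2h)$.*
- **(M3)** *$\sum_K\sum_{v\in K}w(v)|\psi_{v,K}|\le O(L^4)\,u$.*

*Proof.* Let $r=O(L)$ bound the radius in Proposition 4. Put $k=L+1$, $R=kr$, $T=2^{L+1}$ and $\eta=1/(32RT)$.

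Start with $\sigma^1=0\in\mathbb R^A$, and always set
$$x^t_e=\frac{W}{8|A|u_e}\,2^{\lfloor\sigma^t_e\rfloor}.$$
In round $t=1,\dots,T$, let $\rho_t$ be the shortest-path distance for $\ell/h+x^t$. Let $\zeta_t(v,v')$ be the unit flow on a shortest $v$–$v'$ path. Let $p_t(v,\cdot)$ be the distribution proportional to $(1+\rho_t(v,\cdot)/R)^{-k}$, which vanishes outside the component of $v$. Define
$$z^t=\sum_{v,v'}w(v)\,p_t(v,v')\,|\zeta_t(v,v')|,\qquad \sigma^{t+1}_e=\sigma^t_e+\eta z^t_e/u_e.$$
Return $x=x^{T+1}$.

The normalizing constant of $p_t(v,\cdot)$ is at least 1, because of the term $v'=v$. For $\rho>R$ we have $\rho(1+\rho/R)^{-k}\le R2^{-L}$. Hence
$$\sum_{v'}p_t(v,v')\rho_t(v,v')\le2R,\tag{1}$$
and so $\sum_ex^t_ez^t_e\le2RW$.

Let $\Psi_t=\frac{W}{8|A|}\sum_e2^{\sigma^t_e}$, so that $\Psi_1=W/8$. Since $z^t_e\le W\le2^{L+1}u_e$, each increment of $\sigma_e$ is at most 1. Using $2^\delta\le1+\delta$ on $[0,1]$, we get
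$$\Psi_{t+1}-\Psi_t\le2\eta\sum_ex_e^tz_e^t\le W/(8T).$$
Therefore $\sum_eu_ex_e\le\Psi_{T+1}\le W/4$. It also follows that $\sigma_e^{T+1}\le\log(2|A|)\le L+1$, which gives
$$\frac1T\sum_tz^t\le32R(L+1)\,u=O(L^3)\,u.\tag{2}$$

Let $\mathcal K$ be the cover of Proposition 4 for $\ell/h+x$. This gives (M1). Define
$$\mu_K=\frac1T\sum_tp_t(c_K,\cdot),\qquad\psi_{v,K}=\frac1T\sum_t\sum_{v'}p_t(c_K,v')\,\zeta_t(v,v').$$
Prices never decrease, so $\rho_t(v,c_K)\le r$ for all $t$ and all $v\in K$. The unnormalized weights seen from $v$ and from $c_K$ thus differ by a factor at most $(1+r/R)^k<3$. Hence $p_t(c_K,\cdot)\le9\,p_t(v,\cdot)$. Now (M2) follows from (1), and (M3) follows from (2) and (M1). ∎

### 3.2 Reduction to spread-out flows

The next lemma is needed only in the analysis.

**Lemma 10.** *There is $\kappa=O(L^4)$, $\kappa\geq1$, such that for every $y\ge0$ and $q>0$ there are a weighted graph $\omega$ on $U$ and $v$–$v'$ flows $g_{vv'}$ for its edges with*
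$$\sum\omega_{vv'}|g_{vv'}|\le\kappa y\qquad\text{and}\qquad q\,|g_{vv'}|\le\kappa y\ \text{ for each edge }vv'.$$
*Moreover, every $d$ that is routable in $y$, and whose support is pairwise $q$-connected in $y$, is routable in $\omega$.*

*Proof.* Apply Proposition 5 to the support of $y$, and delete the tree edges of capacity less than $q$. Apply Proposition 6 to each remaining subtree, with the vertices of $U$ in that subtree as terminals. Let $\omega$ be the union of the resulting graphs.

The subtrees are edge-disjoint, so $\omega$ embeds in $\mathcal T$ with its capacities multiplied by $O(L)$. A single edge of $\omega$, given weight $q$, embeds in $\mathcal T$. Proposition 5(2) yields both inequalities.

For $d$ as in the statement, Proposition 5(1) shows that the support of $d$ lies in one subtree, and that $d$ is routable in $\mathcal T$. The unique tree flow for $d$ stays inside that subtree. Hence $d$ is routable in $\omega$. ∎

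### 3.3 The construction

The *length scales* are the numbers $h=2^i\min\ell$, $i\ge0$, with $h\le2^{L+1}\max\ell$. There are at most $L^2+L+2$ of them. We carry out the following construction separately for each $h$.

Put $x^0\equiv1$. For $i=0,\dots,L$, let $w_i(v)=\sum_{e\ni v}u_ex^i_e$. Apply Lemma 9 to $w_i$ with $W=2^{1-i}u(A)$, and call the output $x^{i+1}$ and $\mathcal K_i$. We write $K_i(v)$ for the set given by (M1).

By induction, $\sum_eu_ex^i_e\le2^{-i}u(A)$, so each application is valid. In particular, $\sum_ex_e^{L+1}\le1/2$.

Each $K\in\mathcal K_i$ becomes a new vertex, called a *hub*, with distribution $\mu_K$. Hubs with different $(h,i)$ are distinct. We create two kinds of *candidate edges* $a$, each with a value $\gamma_a$.

**Access edges.** For $v\in K\in\mathcal K_0$, create $a=vK$ with $\gamma_a=w_0(v)$ and $\varphi_a=\psi_{v,K}$.

**Transfer edges.** For $K\in\mathcal K_i$ and $K'\in\mathcal K_j$ with $i<j$ and $K\cap K'\ne\emptyset$, create $a=KK'$. Let $\gamma_a$ be the optimal value of the linear program
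$$\max\ \nu(U)\quad\text{s.t.}\quad\partial f=\nu-\nu',\quad0\le\nu\le w_i,\quad0\le\nu'\le w_j,\quad|f|\le u,\quad\ell(f)\le h\,\nu(U),\tag{3}$$
where $f,\nu,\nu'$ are supported on the subgraph induced by $K\cap K'$. If $\gamma_a>0$, take an optimal solution and set
$$\varphi_a=\frac1{\gamma_a}\Big(f-\sum_v\nu(v)\psi_{v,K}+\sum_v\nu'(v)\psi_{v,K'}\Big).$$
This is a $\mu_K$–$\mu_{K'}$ flow.

By (M2), we can give every candidate of scale $h$ the length $\ell'_a=c_1L^2h\ge\ell(\varphi_a)$, for an absolute constant $c_1\geq1$.

Let $M=(L^2+L+2)(2L+4)^2$. The edges of $\Gamma'$ are the candidates with $\gamma_a\ge q/(4\kappa M)$. The capacity $u'_a$ is $4\kappa M\gamma_a$, rounded up to a multiple of $q$. Thus $u'_a\le8\kappa M\gamma_a$.

For each scale, a vertex of $\Gamma$ lies in $O(L^2)$ hubs. Hence each vertex or edge of $\Gamma$ occurs in $O(L^4)$ programs (3). Likewise, a flow $\psi_{v,K}$ with $K\in\mathcal K_i$ occurs in $O(L^2)$ of the flows $\gamma_a\varphi_a$, each time with coefficient at most $w_i(v)$ in absolute value. With (M3), this gives
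$$\sum_a\gamma_a|\varphi_a|\le L^{O(1)}u\qquad\text{and}\qquad\sum_a\gamma_a\le L^{O(1)}u(A).$$
Properties (B1) and (B3) follow.

### 3.4 Routing through the hubs

**Lemma 11.** *We can assign to each simple $s$–$t$ path $P$ of $\Gamma$, $s\ne t$, an $s$–$t$ walk $\widehat P$ of candidate edges such that:*

1. *$\widehat P$ has at most $2L+2$ edges, each of length $O(L^2)\,\ell(P)$.*
2. *For fixed $s,t$, at most $M$ distinct candidates occur in these walks.*
3. *Suppose that paths with weights $\pi_P\ge0$ put load at most $\kappa u_e$ on each $e\in A$. Then their walks, with the same weights, put load at most $2\kappa\gamma_a$ on each candidate $a$.*

*Proof.* Use the least scale $h\ge\ell(P)$, so that $h\le2\ell(P)$. Write $P=v_0,e_1,v_1,\dots$, with $v_0=s$.

For $0\le i\le L+1$, let $k_i$ be the least $k$ with $x^i(e_1)+\dots+x^i(e_k)\ge1$, or $\infty$ if there is none. Then $k_0=1$ and $k_{L+1}=\infty$. Let $I$ be the largest index with $k_I<\infty$. Since $x^{I+1}(P)<1$ and $\ell(P)\le h$, all of $P$ lies in $K^*=K_I(s)$.

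Define a sequence of indices starting at $0$. While the current index $i$ is less than $I$, the next index is some $j>i$ that minimizes $k_j$. The sequence ends at $I$, and the values $k_i$ are nondecreasing along it.

The first half of $\widehat P$ starts at $s$ and visits the hubs $K_i(s)$ for the indices in this sequence. It ends at $K^*$. The second half is built in the same way from $t$ and the reversed path, except that its last hub is $K^*$ instead of $K_I(t)$. All consecutive hubs in a half share the vertex $s$, or the vertex $t$, so the required candidates exist.

Statement 1 is immediate. For each scale, the walk stays among $s$, $t$ and the hubs $K_i(s),K_i(t)$. This gives statement 2.

For statement 3, an access edge $vK$ is used only by paths that have $v$ as an end. Their total weight is at most $\kappa w_0(v)$.

Now consider a step from index $i$ to index $j$ in the first half, and let $P'$ be the prefix $v_0,\dots,v_{k_j-1}$. By the choice of $j$, we have $k_j\le k_{i+1}$ and $k_j\le k_{j+1}$. So $x^{i+1}(P')<1$ and $x^{j+1}(P')<1$. By (M1), $P'$ lies in $K_i(s)\cap K_j(s)$.

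Define a distribution $\nu_i$ by placing mass $x^i(e_k)$ on $v_{k-1}$ for each $k<k_i$, and the remaining mass on $v_{k_i-1}$. The remaining mass is at most $x^i(e_{k_i})$. Therefore
$$\nu_i(v)\le\sum_{e\in P,\ e\ni v}x^i_e.$$
Define $\nu_j$ in the same way. Both distributions are supported on $P'$, since $k_i\le k_j$. The $\nu_i$–$\nu_j$ flow along $P'$ puts at most one unit on each edge and has length at most $h$. The same reasoning applies to the second half, where for the last step we use $P\subseteq K^*$.

Fix a transfer edge $a$. Each walk uses it at most twice. Sum the above distributions and flows over all uses of $a$, with weights $\pi_P/(2\kappa)$. The result is feasible for (3), because the paths have total load at most $\kappa u$. Its value is the load on $a$ divided by $2\kappa$. This proves statement 3. ∎

*Proof of (B2).* Take $\omega$ and $g_{vv'}$ from Lemma 10. After cancelling cycles, each $g_{vv'}$ is the mean of a random simple $v$–$v'$ path $P$, which uses $e$ with probability $|g_{vv'}(e)|$.

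We have $q|g_{vv'}|\le\kappa u$. By Lemma 11(3), the walk $\widehat P$ uses a candidate $a$ with probability at most $2\kappa\gamma_a/q$. If $a$ was discarded, this is less than $1/(2M)$. By Lemma 11(2), $\widehat P$ therefore lies in $\Gamma'$ with probability at least $1/2$.

Condition on this event, and send $\omega_{vv'}$ units along the resulting distribution of walks. Let $y'$ be the total load over all edges $vv'$ of $\omega$. Conditioning at most doubles loads. Lemma 11(3) gives $y'_a\le4\kappa\gamma_a\le u'_a$, and Lemma 11(1) gives $\ell'(y')\le O(L^3)\,\kappa\,\ell(y)$.

Finally, $\omega$ embeds in $y'$, so every vector routable in $\omega$ is routable in $y'$. This completes the proof of Theorem 8. ∎

## 4 The Approximation Algorithm for Cap-SNDP

Split the pairs into $\tau$ classes according to $\lceil\log r_i\rceil$. We solve each class separately and return the union. So assume from now on that $Q/2<r_i\le Q$ for all $i$.

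### 4.1 Preprocessing and the hierarchy of networks

Let $c^*$ be the least value such that the edges of cost at most $c^*$ are feasible. Then $c^*\le\mathrm{opt}\le mc^*$. If $c^*=0$, or $\varepsilon\le m^{-1/2}$, or $m$ is below an absolute constant, these edges are already a good enough solution.

Otherwise, delete the edges of cost above $mc^*$, and raise all costs below $c^*/m$ to $c^*/m$. This at most doubles the optimum. Reduce all capacities above $Q$ to $Q$, which preserves feasibility. Put
$$D=\Big\lceil\sqrt{\tfrac{\log m}{\log\log m}}\Big\rceil,\qquad b=\max\big\{4,\lceil(2m/\varepsilon)^{1/D}\rceil\big\},\qquad q_j=\frac Q4\,b^{\,j-D}\quad(0\le j\le D+1).$$

Delete the edges of capacity below $q_0$. A cut loses at most $mq_0\le\varepsilon Q/8$. Hence there is an edge-set $H$ with $c(H)\le2\,\mathrm{opt}$ and
$$\lambda_H(s_i,t_i)\ge r_i':=(1-\varepsilon/4)\,r_i\qquad\text{for all }i.$$
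Note that $q_D<r'_i\le Q\le q_{D+1}$.

An edge $e$ with $u_e\ge q_j$ has a *level-$j$ copy*, with the same ends, capacity $\min\{u_e,q_{j+1}\}$ and length $c_e/q_j$. We define networks $\Gamma_j=(U_j,A_j,u_j,\ell_j)$ for $j=0,\dots,D$.

- The network $\Gamma_0$ consists of $V$ and the level-0 copies.
- To obtain $\Gamma_{j+1}$, apply Theorem 8 to $\Gamma_j$ with $q=q_{j+1}$, and call the resulting edges *virtual*. Then add the level-$(j+1)$ copies.

Every capacity in $\Gamma_j$ is at least $q_j$.

We take $L$ to be a sufficiently large constant multiple of $\log m$. Then
$$b,\ \Lambda^D\le2^{O(\sqrt{\log m\log\log m})},\qquad b^D=m^{O(1)}.\tag{4}$$
By (B3) and induction, the size of $\Gamma_j$ and the ratio $u_j(A_j)/q_0$ are at most $(2\Lambda)^jm^{O(1)}$. The ratio of its lengths is at most $(\Lambda2^L)^jm^{O(1)}$. So every $\Gamma_j$ is $L$-bounded.

The hierarchy is built in polynomial time. Bit lengths do not compound from level to level, since virtual capacities are polynomially bounded multiples of $q_j$, and virtual lengths have the form $c_1L^22^i\min\ell$.

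For a flow $z$ in $\Gamma_j$, $j\geq1$, let $\Phi z=\sum_az_a\varphi_a$, where the sum is over virtual edges. This is a flow in $\Gamma_{j-1}$. If $z'$ is the virtual part of $z$, then $\partial\Phi z=\sum_v(\partial z')_v\,\mu_v$. In particular, $\partial\Phi z=\partial z'$ whenever $\partial z$ is supported on $V$.

Let $\Pi_j$ be the linear map from flows in $\Gamma_j$ to flows in $G$ that sends the copy of $e$ to $e$, and a virtual edge $a$ to $\Pi_{j-1}\varphi_a$. Define $\overline\Pi_j$ in the same way, but sending $a$ to $\overline\Pi_{j-1}|\varphi_a|$. By (B1) and induction,
$$\overline\Pi_ju_j\le(2\Lambda)^j\,u.\tag{5}$$

### 4.2 The LP relaxation

The LP has a capacity vector $y_j$ on each $\Gamma_j$, shared by all pairs. It also has a flow $z_{ij}$ in $\Gamma_j$ for each pair $i$.
$$
\begin{aligned}
\min\quad&\textstyle\sum_{j=0}^D\ell_j(y_j)\\
\text{s.t.}\quad&|z_{ij}|\le y_j\le2\Lambda u_j&&\forall i,j\\
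&\partial z_{ij}=0&&\forall i,\ \forall j<D\\
&\partial z_{iD}=r_i'(\chi_{s_i}-\chi_{t_i})&&\forall i\\
&\textstyle\big|\sum_{j=0}^D\Pi_jz_{ij}\big|\le u&&\forall i
\end{aligned}\tag{LP}
$$
It has polynomial size. Let $\mathrm{LP}_{\rm opt}$ denote its optimal value.

**Lemma 12.** *(LP) is feasible, and $\mathrm{LP}_{\rm opt}\le2(D+1)(2\Lambda)^D\,b\,c(H)$.*

*Proof.* We define vectors $y_j^*\le u_j$. On the level-$j$ copies of edges of $H$, let $y_j^*$ equal the capacity. On all other copies, let it be zero. On the virtual edges of $\Gamma_{j+1}$, let $y^*_{j+1}$ be the vector that (B2) provides for $y_j^*$.

The copies contribute at most $b\,c(H)$ to $\ell_j(y^*_j)$. By induction, $\ell_j(y_j^*)\le(2\Lambda)^jb\,c(H)$.

Let $g$ be an acyclic flow in $H$ between two vertices that respects the capacities and has value at most $q_{D+1}$. Give an edge $e$ level $0$ if $|g_e|\le q_1$, and level $j\ge1$ if $q_j<|g_e|\le q_{j+1}$. Let $g^j$ be the restriction of $g$ to the edges of level $j$. We also regard $g^j$ as a flow on the level-$j$ copies, where it is bounded by $y_j^*$. Put $g^{\le j}=g^0+\dots+g^j$.

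**Claim.** *If such a flow $g$ has value greater than $q_j$, then $\Gamma_j$ has a flow $f_j$ with $|f_j|\le y_j^*$ and $\partial f_j=\partial g^{\le j}$ that equals $g^j$ on the copies.*

We prove the claim for all $g$ at once, by induction on $j$. For $j=0$, take $f_0=g^0$.

Let $j<D$, and let $g$ go from $s$ to $t$ with value greater than $q_{j+1}$. The vector $d=\partial g^{\le j}$ is routable in $y_j^*$, by induction. It is supported on the set $S$ consisting of $s$, $t$ and the ends of the edges with $|g_e|>q_{j+1}$.

In a path decomposition of $g$, more than $q_{j+1}$ units pass through each vertex of $S$. So $S$ is pairwise $q_{j+1}$-connected in $H$. For distinct $v,v'\in S$, take an acyclic flow in $H$ from $v$ to $v'$ of value exactly $q_{j+1}$. All its edges have level at most $j$. Applying the induction hypothesis to this flow shows that $v$ and $v'$ are $q_{j+1}$-connected in $y_j^*$.

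By (B2), $d$ is therefore routable in the virtual part of $y^*_{j+1}$. Adding $g^{j+1}$ gives $f_{j+1}$, and the claim follows.

For pair $i$, apply the claim to an acyclic flow $g$ of value $r'_i$ from $s_i$ to $t_i$. Set
$$z_{iD}=f_D,\qquad z_{ij}=f_j-\Phi f_{j+1}\quad(j<D).$$
For $j<D$, this is a circulation, since $\partial\Phi f_{j+1}=\partial g^{\le j}$. Moreover, $\Pi_0f_0=g^0$ and $\Pi_jf_j-\Pi_{j-1}\Phi f_j=g^j$. The sum telescopes to $\sum_j\Pi_jz_{ij}=g$, and $|g|\le u$.

Finally, take $y_D=y_D^*$ and $y_j=y_j^*+\sum_ay^*_{j+1}(a)|\varphi_a|$ for $j<D$. These vectors do not depend on $i$, and they satisfy $|z_{ij}|\le y_j$. By (B1), $y_j\le2\Lambda u_j$ and $\ell_j(y_j)\le\ell_j(y_j^*)+\ell_{j+1}(y_{j+1}^*)$. ∎

### 4.3 The rounding algorithm

We first turn one flow in $\Gamma_j$ into a random flow in $G$.

**Lemma 13.** *Let $z$ be a flow in $\Gamma_j$ with $|z|\le\theta u_j$, where $\theta\ge1$. Suppose that $\partial z$ is supported on $V$ and that its entries are multiples of $q_j$. In polynomial time we can sample a flow $Z$ in $G$, called a* realization *of $z$, such that always*
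$$\partial Z=\partial z,\qquad|Z|\le\theta(4\Lambda)^{j+1}u,$$
*and*
$$\mathbb EZ=\Pi_jz,\qquad\mathbb E|Z|\le\overline\Pi_j|z|,\qquad\mathbb E\,c(\operatorname{supp}Z)\le\ell_j(z).$$

*Proof.* Round $z$ without bias to a flow $\tilde z$ in multiples of $q_j$, as in Section 2.2. Since $u_j\ge q_j$, we have $|\tilde z|\le2\theta u_j$.

Move the flow on each copy to its original edge $e$. If this flow is nonzero, its contribution to $\ell_j(\tilde z)$ is at least $c_e$. For $j=0$, this defines $Z$.

For $j\ge1$, also add a realization of $\Phi\tilde z$. It exists by induction, because $\partial\Phi\tilde z$ is supported on $V$, its entries are multiples of $q_j$, and $|\Phi\tilde z|\le2\theta\Lambda u_{j-1}$ by (B1). The congestion of $Z$ is at most $2\theta+2\theta\Lambda(4\Lambda)^j\le\theta(4\Lambda)^{j+1}$.

The three expectations follow by conditioning on $\tilde z$. We use $\mathbb E\tilde z=z$, $\mathbb E|\tilde z|=|z|$ and $\ell_{j-1}(\varphi_a)\le\ell_j(a)$. ∎

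Rounding each pair separately would be too expensive. The next lemma lets all pairs share the same samples. We identify an oriented cycle $C$ with its unit circulation.

**Lemma 14.** *Given capacities $y$ on $\Gamma_j$, we can find in polynomial time simple cycles $C$ with weights $\omega_C\geq0$ such that $\sum_C\omega_C|C|\le O(L)\,y$. Every circulation $z$ with $|z|\le y$ can be written as $\sum_C\theta_C\omega_CC$ with all $|\theta_C|\le1$.*

*Proof.* Apply Proposition 7 to the support of $y$. For each $T$ and each edge $e=vv'$ of the support, subtract $R_T(\chi_v-\chi_{v'})$ from the unit flow on $e$. The result is an integral circulation $C_{T,e}$. Decompose it into simple cycles that follow its direction, and give each of them weight $\lambda_Ty_e$.

The load bound follows from Proposition 7. If $\partial z=0$, linearity of $R_T$ gives $z=\sum_T\lambda_T\sum_ez_eC_{T,e}$. So the coefficients $z_e/y_e$ work. ∎

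Now fix an optimal solution of (LP). We form a collection of flows $f$, called *atoms*, each with a probability $\pi_f$.

**Path atoms.** The vector $y_D/q_D$ satisfies the Steiner forest cut constraints for the pairs. So we can find a forest $J$ in $\Gamma_D$ that connects every pair and has $q_D\,\ell_D(J)\le2\ell_D(y_D)$.

In each tree of $J$, list the terminals in depth-first order. For every two consecutive terminals, create an atom that sends $q_D$ units along the tree path between them, with $\pi_f=1$. Each edge of $J$ lies in at most two such paths.

Let $P_i$ be the unit flow on the $s_i$–$t_i$ path of $J$. Then $q_DP_i$ is a sum of path atoms with coefficients in $\{0,\pm1\}$.

Put $\hat y_D=y_D+Q\,\mathbf 1_J$, and $\hat y_j=y_j$ for $j<D$. Then $z_{iD}-r'_iP_i$ is a circulation bounded by $\hat y_D$. Since $Q=4q_D$,
$$\hat y_j\le6\Lambda u_j,\qquad\sum_j\ell_j(\hat y_j)\le9\,\mathrm{LP}_{\rm opt}.$$

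**Cycle atoms.** Apply Lemma 14 to each $\hat y_j$. For each resulting cycle $C$ in $\Gamma_j$ with $\omega_C>0$, create $\lceil\omega_C/q_j\rceil$ atoms equal to $q_jC$. Give them equal probabilities that sum to $\omega_C/q_j$. There are polynomially many atoms.

An atom $f$ in $\Gamma_j$ has $|f|\le q_j\le u_j$, so Lemma 13 applies to it with $\theta=1$. We write $\Pi f$ for $\Pi_jf$. By construction,
$$\sum_{f\text{ in }\Gamma_j}\pi_f|f|\le O(L)\,\hat y_j.\tag{6}$$
Also, for each pair $i$ there are coefficients $|\theta_{if}|\le4$ such that
$$g_i:=\sum_j\Pi_jz_{ij}=\sum_f\theta_{if}\,\pi_f\,\Pi f.\tag{7}$$
The path atoms in (7) account for $r_i'P_i$, and the cycle atoms account for the remaining circulations.

By Lemma 13, (5) and (6), there is $\Delta=\Lambda^{O(D)}$ such that the realizations $Z_f$ satisfy
$$4|Z_f|\le\Delta u\quad\text{always},\qquad4\sum_f\pi_f\,\mathbb E|Z_f|\le\Delta u.\tag{8}$$

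> **Algorithm 1** (one class of requirements)
>
> 1. Preprocess the instance and build $\Gamma_0,\dots,\Gamma_D$.
> 2. Solve (LP) and form the atoms.
> 3. Let $N=\lceil c_2\Delta^2\varepsilon^{-2}\log m\rceil$, for a large constant $c_2$. Independently for each atom $f$ and each $k=1,\dots,N$, let $Z_{f,k}$ be a fresh realization of $f$ with probability $\pi_f$, and zero otherwise.
> 4. Let $F$ be the union of the supports of all the $Z_{f,k}$.

**Lemma 15.** *With probability at least $3/4$, we have $\lambda_F(s_i,t_i)\ge(1-\varepsilon)r_i$ for all $i$.*

*Proof.* The flow
$$X_i=\frac1N\sum_{f,k}\theta_{if}Z_{f,k}$$
is supported on $F$. Path atoms are always realized, and realizations of cycle atoms are circulations. Hence $\partial X_i=r_i'(\chi_{s_i}-\chi_{t_i})$ in every outcome. By (7), $\mathbb EX_i=g_i$, and the last constraint of (LP) gives $|g_i|\le u$.

Fix an edge $e$. By (8), $X_i(e)$ is a sum of independent terms of absolute value at most $\Delta u_e/N$. Their second moments sum to at most $\Delta^2u_e^2/N$. Bernstein's inequality gives
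$$\Pr\big[\,|X_i(e)-g_i(e)|>\varepsilon u_e/2\,\big]\le2\exp\!\big(-\varepsilon^2N/(16\Delta^2)\big).$$
There are $O(m^3)$ choices of a pair and an edge. So with probability at least $3/4$, we have $|X_i|\le(1+\varepsilon/2)u$ for all $i$. Scaling $X_i$ down gives a flow within the capacities, of value $r'_i/(1+\varepsilon/2)\ge(1-\varepsilon)r_i$. ∎

### 4.4 Total Cost

By Lemma 13 and (6),
$$\mathbb E\,c(F)\le N\sum_j\sum_{f\text{ in }\Gamma_j}\pi_f\,\ell_j(f)\le O(NL)\,\mathrm{LP}_{\rm opt}.$$
With probability at least $1/2$, the set $F$ satisfies Lemma 15 and costs at most four times this bound. Both conditions can be tested, and we repeat steps 3 and 4 until they hold. Since $\varepsilon>m^{-1/2}$, the number $N$ is polynomial, and so is the expected running time.

By Lemma 12 and (4), the cost for one class is at most
$$\varepsilon^{-2}\,b\,\Lambda^{O(D)}\,\mathrm{opt}=\varepsilon^{-2}\,2^{O(\sqrt{\log m\log\log m})}\,\mathrm{opt}.$$
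Summing over the $\tau$ classes proves **Theorem 1**. ∎

## 5 Hardness of Bicriteria Approximation

A Label Cover instance consists of a biregular bipartite graph $(X,Y,\mathcal E)$ with degrees $d_X,d_Y$, a label set $\Sigma$, and a relation $\pi_{vw}\subseteq\Sigma^2$ for each $vw\in\mathcal E$. A labeling satisfies $vw$ if the labels of $v$ and $w$ form a pair in $\pi_{vw}$. We use the following consequence of the PCP theorem and parallel repetition.

**Proposition 16** ([ALM+98, Raz98, Fei98]). *Given a 3SAT formula on $N$ variables and an integer $p\ge1$, one can construct such an instance in time $N^{O(p)}$. If the formula is satisfiable, some labeling satisfies all of $\mathcal E$. Otherwise, every labeling satisfies at most $2^{-p}|\mathcal E|$ edges.*

One layer of our reduction is a variant of the label-cover flow gadget of [EKS05, CCKK15]. In an undirected graph, flow can bypass the labeling by crossing the middle of this gadget three times instead of once. We amplify this constant-factor penalty by substituting the gadget into itself, in the spirit of the self-improvement argument for longest paths [KMR97]. A similar balance between depth and size appears in [CKN17].

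### 5.1 The construction

Fix an integer $\kappa\geq 1$. Put $\beta=2^\kappa$ and $p=6\kappa+8$, and take the instance of Proposition 16. Let $Q_k=|\mathcal E|^k$ and $r=Q_{2\kappa}$. *Safe* edges have capacity $r$, and all other edges have capacity 1.

We define graphs $G_k$ with terminals $s,t$, for $0\le k\le2\kappa$. The graph $G_0$ is one $s$–$t$ edge of capacity 1 and cost 1. For $k\ge1$, the graph $G_k$ has the following parts.

- A safe *gate* edge $ss'$ of cost $Q_k$.
- For each $v\in X$, a set of $d_XQ_{k-1}$ parallel edges $s'v$ of cost zero. For each $w\in Y$, a set of $d_YQ_{k-1}$ parallel edges $wt$ of cost zero.
- For each $v\in X\cup Y$ and $a\in\Sigma$, a safe *label edge* from $v$ to a new vertex $(v,a)$. Its cost is $d_XQ_{k-1}$ if $v\in X$, and $d_YQ_{k-1}$ if $v\in Y$.
- For each $vw\in\mathcal E$ and $(a,a')\in\pi_{vw}$, a copy of $G_{k-1}$ whose terminals are $(v,a)$ and $(w,a')$.

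Each step multiplies the number of edges by $N^{O(\kappa)}$. So $G_{2\kappa}$ has $m\le N^{O(\kappa^2)}$ edges. Also, $G_k$ has an $s$–$t$ cut of capacity $Q_k$.

### 5.2 Analysis

**Lemma 17.** *If the formula is satisfiable, then $G_k$ has an edge-set of cost at most $(3k+1)Q_k$ that carries $Q_k$ units of flow from $s$ to $t$.*

*Proof.* The case $k=0$ is clear. For $k\ge1$, buy the gate, the zero-cost edges and the label edges of a perfect labeling. These cost $3Q_k$. For each edge of $\mathcal E$, recursively buy a solution in the copy selected by the labeling, and send $Q_{k-1}$ units through it. The total cost is at most $3Q_k+|\mathcal E|(3k-2)Q_{k-1}=(3k+1)Q_k$. ∎

**Lemma 18.** *Suppose that the formula is unsatisfiable. If $F\subseteq E(G_k)$ carries a flow of value $f$ from $s$ to $t$ while exceeding capacities by a factor at most $\beta$, then*
$$c(F)\ge\min\{2^k/\beta,\ \beta\}\cdot f.$$

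*Proof.* We use induction on $k$, and may assume $f>0$. For $k=0$, we have $f\le\beta$ and $c(F)=1$.

Let $k\ge1$. Make the flow acyclic and decompose it into simple paths. Each path crosses an odd number of copies of $G_{k-1}$. By acyclicity, all paths through a given copy cross it in the same direction. Call a path *direct* if it crosses exactly one copy.

Suppose first that the direct paths carry at most $f/2$. Then the flow values through the copies sum to at least $f/2+3f/2=2f$. Applying the induction hypothesis to each copy proves the bound.

Now suppose that the direct paths carry more than $f/2$. We show that $c(F)\ge\beta f$. Assume the contrary. The gate lies in $F$, so $f>Q_k/\beta$.

Call $v\in X\cup Y$ *heavy* if $F$ contains more than $8\beta^2$ of its label edges. There are at most $\beta f/(8\beta^2d_XQ_{k-1})$ heavy vertices in $X$. Each receives at most $\beta d_XQ_{k-1}$ units from $s'$. So the direct paths through heavy vertices of $X$ carry at most $f/8$. The same bound holds for $Y$.

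The remaining direct paths carry more than $f/4>Q_k/(4\beta)$. A copy carries at most $\beta Q_{k-1}$. Hence more than $|\mathcal E|/(4\beta^2)$ copies join some $(v,a)$ to some $(w,a')$, where neither $v$ nor $w$ is heavy and both label edges lie in $F$.

Give each vertex independently a uniformly random label among those whose label edges lie in $F$, or an arbitrary label if there is none. Each of the above copies has both its labels chosen with probability at least $1/(64\beta^4)$. For different copies over the same edge of $\mathcal E$, these events are disjoint. The expected number of satisfied edges therefore exceeds
$$|\mathcal E|/(256\beta^6)=2^{-p}|\mathcal E|,$$
a contradiction. ∎

*Proof of Theorem 2.* Take $G_{2\kappa}$ with the single requirement $r$. If the formula is satisfiable, then $\mathrm{opt}\le(6\kappa+1)r$, by Lemma 17.

If it is unsatisfiable, consider any $F$ with $\lambda_F(s,t)\ge r/\beta$. Scaling its flow by $\beta$ and applying Lemma 18 gives $c(F)\ge2^\kappa r$.

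So for $\kappa\ge13$, a $(2^{\kappa/2},2^{\kappa/2})$-approximation decides satisfiability. (An infeasible instance is recognized by one maximum-flow computation.) The instance has $\log m=O(\kappa^2\log N)$. We choose $\kappa$ in three ways.

1. A large constant $\kappa$ gives a polynomial-time reduction.
2. Let $\kappa=\lceil\log^aN\rceil$ for a constant $a\ge1/\delta$. The reduction is quasi-polynomial, and $\log^{1/2-\delta}m=o(\kappa)$.
3. Let $\kappa=\lceil N^{1/3}\rceil$. The reduction takes time $2^{o(N)}$, and $\sqrt{\log m/\log\log m}=O(\kappa)$.

These choices prove the three parts of **Theorem 2**. ∎
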